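\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\tO}{\wt O}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\LCD}{LCD}
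\allowdisplaybreaks

\title{On the first-order term in the Spielman--Teng problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be an $n\times n$ matrix whose entries are independent copies of a subgaussian random variable $\xi$ with mean $0$ and variance $1$, and put $F(\eps)=1-e^{-\eps-\eps^2/2}$. We prove that the least singular value of $M$ satisfies
\[\PP\big(\s_n(M)\le \eps n^{-1/2}\big)=F(\eps)+\frac{2\,\E\xi^4-7}{4n}\,\eps F'(\eps)+O\big(\eps n^{-13/12}+e^{-cn}\big)\]
for all $\eps\ge0$. This gives the optimal rate in a theorem of Sah, Sahasrabudhe and Sawhney. It also shows that the Spielman--Teng inequality, recently established for random signs, holds whenever $\E\xi^4<7/2$ and fails whenever $\E\xi^4>7/2$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{least singular value} $\s_n(A)=\min_{\|x\|_2=1}\|Ax\|_2$ of an $n\times n$ matrix $A$ is its distance from the set of singular matrices. When $A$ is random, the lower tail of $\s_n(A)$ controls the stability of linear solvers, and is a basic input to the study of non-Hermitian spectra.

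Let $M$ be an $n\times n$ matrix whose entries are independent copies of a real subgaussian random variable $\xi$ with mean $0$ and variance $1$, and let $G$ be such a matrix with standard normal entries. Edelman \cite{Ede88} showed that $\PP(\s_n(G)\le\eps n^{-1/2})\le\eps$. Spielman and Teng \cite{ST02} conjectured that for uniform $\pm1$ entries one has
\begin{equation}\label{eq:ST}
\PP\big(\s_n(M)\le\eps n^{-1/2}\big)\le\eps+e^{-cn}\qquad\text{for all }\eps\ge0 .
\end{equation}
For general $\xi$, Sah, Sahasrabudhe and Sawhney \cite{SSS25} proved that
\begin{equation}\label{eq:SSS}
\PP\big(\s_n(M)\le\eps n^{-1/2}\big)=\big(1+O((\log n)^{-1/16})\big)\,\PP\big(\s_n(G)\le\eps n^{-1/2}\big)+O(e^{-cn}),
\end{equation}
which gives \eqref{eq:ST} up to a factor $1+o(1)$. They suspected that for some $\xi$ this factor is really needed. Very recently He and Cheng \cite{HC26}, and independently Gong \cite{Gon26}, proved \eqref{eq:ST} for uniform signs.

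In this paper we decide whether \eqref{eq:ST} holds for every subgaussian $\xi$, apart from those with one borderline value of the fourth moment.

\begin{theorem}\label{thm:threshold}
Let $\xi$ be subgaussian with mean $0$ and variance $1$. There is $c=c(\xi)>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item If $\E\xi^4<7/2$, then $\PP(\s_n(M)\le\eps n^{-1/2})\le\eps+e^{-cn}$ for all $\eps\ge0$.
\item If $\E\xi^4>7/2$, then $\PP(\s_n(M)\le\eps n^{-1/2})\ge(1+c/n)\eps$ for all $e^{-cn}\le\eps\le cn^{-1/2}$. In particular, \eqref{eq:ST} fails for every positive value of its constant.
\end{enumerate}
\end{theorem}

For example, let $\xi$ be a random sign which is retained with probability $p$, replaced by $0$ otherwise, and normalized. Then \eqref{eq:ST} is true for $p>2/7$ and false for $p<2/7$.

We deduce Theorem~\ref{thm:threshold} from our main result, which sharpens \eqref{eq:SSS}. It says that, to first order in $1/n$ and at all scales down to exponentially small ones, the entry distribution acts on the least singular value by a dilation.

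\begin{theorem}\label{thm:main}
Let $\xi$ be subgaussian with mean $0$ and variance $1$, and let $\kappa=\E\xi^4-3$. Then, for all $\eps\ge0$,
\[\PP\big(\s_n(M)\le\eps n^{-1/2}\big)=\big(1+O(n^{-13/12})\big)\,\PP\Big(\s_n(G)\le\Big(1+\frac{\kappa}{2n}\Big)\eps n^{-1/2}\Big)+O(e^{-cn}),\]
where $c>0$ and the implicit constants depend only on $\|\xi\|_{\psi_2}$.
\end{theorem}

Thus the error $(\log n)^{-1/16}$ in \eqref{eq:SSS} may be replaced by $1/n$, and by nothing smaller when $\kappa\neq0$. No symmetry or smoothness of $\xi$ is assumed. Evaluating the Gaussian probability gives an explicit expansion.

\begin{corollary}\label{cor:expansion}
Let $F(\eps)=1-e^{-\eps-\eps^2/2}$. In the setting of Theorem~\ref{thm:main}, for all $\eps\ge0$,
\[\PP\big(\s_n(M)\le\eps n^{-1/2}\big)=F(\eps)+\frac{2\,\E\xi^4-7}{4n}\,\eps F'(\eps)+O\big(\min\{\eps,1\}\,n^{-13/12}+e^{-cn}\big).\]
\end{corollary}

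This is new even for uniform signs. There the arguments of \cite{HC26,Gon26} give the upper bound $\eps(1-\frac1{2n}+o(\frac1n))$ for $e^{-cn}\le\eps\le n^{-c}$. Corollary~\ref{cor:expansion} shows that the true value, for $e^{-cn}\le\eps=o(n^{-1/2})$, is $\eps(1-\frac5{4n}+o(\frac1n))$.

We do not settle \eqref{eq:ST} when $\E\xi^4=7/2$, and we do not expect the exponent $13/12$ to be optimal. We also make no attempt to optimize the term $e^{-cn}$, whose sharp exponential rate for signs is obtained in \cite{Gon26}.

\subsection{Corrections to universality}
Tao and Vu \cite{TV10} proved that the distribution function of $n^{1/2}\s_n(M)$ converges to $F$ with additive error $O(n^{-c})$, and Wang \cite{Wan22} obtained an error of order $n^{-1/2+o(1)}$. Errors of this size hide the dependence on $\xi$. That dependence was exhibited by Edelman, Guionnet and P\'ech\'e \cite{EGP16}, who found a correction of order $1/n$, proportional to the fourth cumulant, at each fixed $\eps$. Their theorem concerns \emph{complex} matrices with a Gaussian component of constant size, for which a determinantal formula is available. Theorem~\ref{thm:main} is the counterpart of their result for real square matrices. It allows discrete entries and is uniform in $\eps$.

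\subsection{History of the lower tail}
The first polynomial lower bounds on $\s_n(M)$ for discrete entries are due to Rudelson \cite{Rud08} and to Tao and Vu \cite{TV09}. Rudelson and Vershynin \cite{RV08} then proved \eqref{eq:ST} with $C\eps$ in place of $\eps$, by measuring the arithmetic structure of kernel vectors through their least common denominator. Their extension to rectangular matrices \cite{RV09} is the main external input to this paper. At $\eps=0$, Tikhomirov \cite{Tik20} showed that a sign matrix is singular with probability $(1/2+o(1))^n$, and Hu, Song and Wu \cite{HSW26} recently obtained the asymptotic $(2+o(1))n^22^{-n}$.

The leading constant in the lower tail was identified in \cite{TV10} for polynomially small $\eps$ and in \cite{SSS25} in general. The papers \cite{HC26,Gon26} bound the next term from above for signs. They do so at one tiny reference scale, by estimating a surface integral using the fact that all rows have the same length, and then transfer this bound to other scales. Our computation of the next term is different and two-sided. Our transfer to exponentially small scales is close to theirs.

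\section{Outline of proof}\label{sec:outline}

The main part of the proof treats $n^{-10}\le\eps\le\log n$. We write $A\succ A'$ if $A-A'$ is positive definite.

\subsection{A weighted problem}
A \emph{weight matrix} is an $n\times n$ diagonal matrix $D$ with non-negative entries and trace $1$. We define
\[p_M(\eps,D)=\PP\big(M^TM\not\succ\eps^2D\big),\qquad\text{so that}\qquad p_M(\eps):=p_M(\eps,I/n)=\PP\big(\s_n(M)\le\eps n^{-1/2}\big).\]
If $D$ has only $m$ non-zero entries, then $p_M(\eps,D)$ is a probability about an $m\times m$ matrix whose rows are conditionally independent and nearly Gaussian. So we would like to replace $I/n$ by
\begin{equation}\label{eq:Dk}
D_k=\frac1k\sum_{t=1}^k e_{i_t}e_{i_t}^T,
\end{equation}
where $i_1,\dots,i_k$ are uniform in $[n]$, independent of each other and of $M$, and $k$ is a small power of $n$. This is, in essence, the sampling idea of Tao and Vu \cite{TV10}. On its own it introduces an error that is a negative power of $k$, far larger than the term we are looking for.

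\subsection{A sampling step}
Our main observation is that the sampling error can be cancelled. We show that there are absolute constants $a_1,\dots,a_{400}$ such that, for $k=\lceil n^{1/11}\rceil$,
\begin{equation}\label{eq:outline-sampling}
p_M(\eps)=\sum_{l=1}^{400}a_l\,\E\,p_M(\eps,D_{lk})+O(\eps n^{-5/4}).
\end{equation}
This is Richardson extrapolation. It is a familiar way to remove the bias of a \emph{smooth} function of a sample mean; see Koltchinskii \cite{Kol22} for covariance operators. The difficulty is that $p_M(\eps,D)$ need not be continuous in $D$, and for signs it is piecewise constant. We prove that, after conditioning on all but about $\log^4n$ rows, it is within $O(\eps n^{-5/4})$ of a smooth function. This rests on a bound for the joint characteristic function of certain linear and quadratic forms in the remaining rows.

\subsection{An Edgeworth replacement step}
For weight matrices such as $D_{lk}$, an Edgeworth expansion of the rows of the small matrix gives
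\begin{equation}\label{eq:outline-edgeworth}
p_M(\eps,D)=p_G\big((1+\kappa/2n)\eps,D\big)+O\big(\eps n^{-12/11+o(1)}\big).
\end{equation}
The event in question is invariant under changing the sign of a row and under rotating all rows together. The first symmetry removes the odd terms of the expansion. The second makes the square of the third cumulant negligible, and turns the fourth cumulant into a dilation. We then apply \eqref{eq:outline-sampling} to both $M$ and $G$.

\subsection{Rescaling}
Finally we show that $p_M(\eps)$ is linear for $\eps\le n^{-10}$, up to a relative error $n^{-11/10}$ and an exponentially small additive error. The plan of rescaling $\eps$ after exposing all but one row is from \cite{SSS25}. Linearity with relative error $o(1/n)$ was proved for signs by He and Cheng \cite{HC26} (see also \cite{Gon26}), and our proof for general $\xi$ follows the scheme of \cite{HC26}.

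\subsection{Organization of the paper}
Section~\ref{sec:geometric} contains the linear algebra and an exact Gaussian formula. Section~\ref{sec:quasi} lists the quasirandomness properties that we need, and these are verified in the appendices. We prove \eqref{eq:outline-sampling} in Sections~\ref{sec:sampling1} to~\ref{sec:sampling3} and \eqref{eq:outline-edgeworth} in Section~\ref{sec:edgeworth}. Section~\ref{sec:rescaling} is the rescaling step, and Section~\ref{sec:final} completes the proofs.

\subsection{Global notation}
All constants depend only on $\|\xi\|_{\psi_2}$ and on any indicated subscripts, and $n$ is sufficiently large. We write $\tO(x)$ for $O(x(\log n)^{O(1)})$. A quantity is \emph{negligible} if it is $O_A(n^{-A})$ for every $A$. An event holds \emph{with very high probability} if its complement has negligible probability. For matrices, $\|\cdot\|$, $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\max}$ are the operator norm, the Hilbert--Schmidt norm and the largest absolute value of an entry. Singular values are listed in decreasing order.

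We let $M_m$ be the matrix of the first $n-m$ rows of $M$. When it has full row rank, we let $M_m^+=M_m^T(M_mM_m^T)^{-1}$, we let $V$ be an $n\times m$ matrix whose columns are an orthonormal basis of $\ker M_m$, and we put $P=VV^T$. The letter $g$ denotes a standard Gaussian vector, and $\kappa_p$ is the $p$th cumulant of $\xi$, so that $\kappa=\kappa_4$. We set
\[r=\lceil\log^4n\rceil,\qquad L=\lceil n^{1/1000}\rceil,\qquad\lambda_n=1+\kappa/2n.\]
Lastly, we fix a random variable $\nu$ with an even Schwartz density $\rho$ whose Fourier transform $\wh\rho$ is supported in $[-1,1]$. One may take $\rho$ proportional to the square of the Fourier transform of an even smooth bump on $[-1/2,1/2]$. All moments of $\nu$ are finite, so $|\nu|\le L^{1/2}$ with very high probability.

\section{A geometric reduction of the weighted problem}\label{sec:geometric}

Suppose that $M_m$ has full row rank and let $X$ be the matrix of the last $m$ rows of $M$. The $n\times n$ matrix
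\[B=\big(\,n^{1/2}V\ \ \ M_m^+\,\big)\]
is invertible. Given a symmetric $n\times n$ matrix $\Sigma$, split it into blocks $\Sigma_{11},\Sigma_{12},\Sigma_{21},\Sigma_{22}$, where $\Sigma_{11}$ is $m\times m$. Provided that $\Sigma_{11}\succ0$ and $\eps^2H\prec I$, we define
\begin{equation}\label{eq:defs}
\begin{gathered}
H=\Sigma_{22}-\Sigma_{21}\Sigma_{11}^{-1}\Sigma_{12},\qquad R=M_m^+-n^{1/2}V\Sigma_{11}^{-1}\Sigma_{12},\qquad Q=n^{-1}R(I-\eps^2H)^{-1}R^T,\\
Y=XV\Sigma_{11}^{-1/2},\qquad W=n^{-1}I+XQX^T.
\end{gathered}
\end{equation}
The next lemma extends the rank-one update formula used in \cite{SSS25} to several rows and general weights.

\begin{lemma}\label{lem:schur}
Let $D$ be a weight matrix and $\Sigma=B^TDB$. If $\Sigma_{11}\succ0$ and $\eps^2H\prec I$, then $M^TM\succ\eps^2D$ if and only if $YY^T\succ\eps^2W$.
\end{lemma}

\begin{proof}
Each $w\in\R^n$ is uniquely of the form $w=n^{1/2}V\Sigma_{11}^{-1/2}a+Rz$ with $a\in\R^m$ and $z\in\R^{n-m}$. We have $M_mw=z$ and $w^TDw=\|a\|_2^2+z^THz$. Therefore
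\[\|Mw\|_2^2-\eps^2w^TDw=z^T(I-\eps^2H)z+\|n^{1/2}Ya+XRz\|_2^2-\eps^2\|a\|_2^2.\]
This is positive definite in $z$ when $a=0$, and its minimum over $z$ is $a^TY^TW^{-1}Ya-\eps^2\|a\|_2^2$. So $M^TM\succ\eps^2D$ exactly when $\s_m(W^{-1/2}Y)>\eps$. As $Y$ is square, this is equivalent to $YY^T\succ\eps^2W$.
\end{proof}

For weights of small support there is a simpler reduction.

\begin{lemma}\label{lem:sparse-reduction}
If $D$ vanishes outside its bottom right $m\times m$ corner $D'$, then $MM^T\succ\eps^2D$ if and only if $(XV)(XV)^T\succ\eps^2D'$.
\end{lemma}

\begin{proof}
We have $M_mM_m^T\succ0$, and $\min_z\|M_m^Tz+X^Ta\|_2=\|V^TX^Ta\|_2$ for each $a\in\R^m$.
\end{proof}

In the Gaussian case the weighted problem can be solved exactly. For equal weights this is a form of Edelman's formula \cite{Ede88}. The general case is a short Wishart computation, for which we claim no novelty. For $t\in[0,\infty)^m$ define
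\begin{equation}\label{eq:cG}
\cG(t)=1-\E\exp\Big(-\frac12\sum_at_a-\Big(\sum_at_ag_a^2\Big)^{1/2}\Big).
\end{equation}

\begin{lemma}\label{lem:gaussian}
If $G'$ is an $m\times m$ standard Gaussian matrix, then $\PP(G'G'^T\not\succ\diag(t))=\cG(t)$. In particular, $p_G(\eps,D)=\cG(\eps^2d)$, where $d$ lists the non-zero entries of $D$.
\end{lemma}

\begin{proof}
Put $T=\diag(t)$. The matrix $G'G'^T$ has density proportional to $(\det S)^{-1/2}e^{-\tr S/2}$ on $\{S\succ0\}$. For $A\succ0$ we have $(\det A)^{-1/2}\propto\int e^{-z^TAz/2}\,dz$ and $\int_{S\succ0}e^{-\tr(AS)/2}\,dS\propto(\det A)^{-(m+1)/2}$. Hence, with constants depending only on $m$,
\begin{align*}
\PP(G'G'^T\succ T)&\propto e^{-\tr T/2}\int_{S\succ0}\det(S+T)^{-1/2}e^{-\tr S/2}\,dS\\
&\propto e^{-\tr T/2}\int_{\R^m}e^{-z^TTz/2}(1+\|z\|_2^2)^{-(m+1)/2}\,dz.
\end{align*}
The last factor is proportional to the density of $g/|g_0|$, where $g_0$ is an independent standard normal. Now use $\E e^{-x^2/(2g_0^2)}=e^{-|x|}$, and take $T=0$ to identify the constant.
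\end{proof}

\section{Quasirandomness of the exposed rows}\label{sec:quasi}

We use two theorems of Rudelson and Vershynin throughout. The first is \cite[Theorem~1.1]{RV09} applied to $M_m^T$. The second combines Theorems 1.1 and 2.1 of \cite{RV13}.

\begin{theorem}\label{thm:RV}
For $1\le m<n$ and $t\ge0$, we have $\PP(\s_{n-m}(M_m)\le tmn^{-1/2})\le(Ct)^{m+1}+e^{-cn}$.
\end{theorem}

\begin{theorem}\label{thm:HW}
Let $x$ have independent entries with mean $0$, variance $1$ and bounded subgaussian norm. For a fixed matrix $A$ (square in the first inequality) and $t\ge0$,
\[\PP\big(|x^TAx-\tr A|>t\big)\le2e^{-c\min\{t^2/\|A\|_{\HS}^2,\,t/\|A\|\}},\qquad\PP\big(\big|\|Ax\|_2-\|A\|_{\HS}\big|>t\big)\le2e^{-ct^2/\|A\|^2}.\]
\end{theorem}

For $1\le m\le n^{1/3}$, call $M_m$ \emph{regular} if it has full row rank and the following hold.
\begin{itemize}
\item[(R1)] $\s_{n-i}(M_m)\ge c_1in^{-1/2}$ whenever $\max\{m,\log^2n\}\le i<n$.
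\item[(R2)] $\s_{n-i}(M_m)\le C_1in^{-1/2}$ whenever $\max\{m,\log^4n\}\le i\le n^{1/2}$.
\item[(R3)] If $m\ge\log^4n$, then $\|M_m^+\|_{\HS}^2\le2n/m$, every row of $M_m^+$ has norm at most $1$, and $|P_{jj}-m/n|\le C_1m^{1/2}(\log n)/n$ for every $j$. In particular $P_{jj}\le2m/n$.
\end{itemize}

\begin{lemma}\label{lem:regular}
For suitable $c_1,C_1>0$ and all $1\le m\le n^{1/3}$, the matrix $M_m$ is regular with very high probability.
\end{lemma}

We also need to know that vectors which are almost annihilated by $M_m$ have no arithmetic structure. This use of \cite{RV09} for approximate kernel vectors appears in \cite{HC26,Gon26}. Call $M_m$ \emph{unstructured} if it has full row rank and
\begin{equation}\label{eq:unstructured}
\prod_{j\notin J}\frac{|\E e^{(s_j+iy_j)\xi}|}{\E e^{s_j\xi}}\le\exp\big(-c_0\min\{\|y\|_2^2,n\}\big)
\end{equation}
for all $s\in[-1,1]^n$, all $J\subset[n]$ with $|J|\le c_0n$, and all $y\in\R^n$ such that
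\begin{equation}\label{eq:admissible}
\|y\|_2\le e^{c_0n/m}\qquad\text{and}\qquad\|M_my\|_2\le c_0n^{1/2}\min\{\|y\|_2,n^{1/2}\}.
\end{equation}
We take $s=0$ everywhere except in Section~\ref{sec:edgeworth}.

\begin{lemma}\label{lem:unstructured}
For suitable $c_0>0$ and all $1\le m\le n^{1/3}$, the matrix $M_m$ is unstructured with probability at least $1-e^{-c_0n}$.
\end{lemma}

These lemmas are proved in Appendices~\ref{app:regular} and~\ref{app:unstructured}. Recall Esseen's inequality, which says that $\PP(|S-z|\le t)\le Ct\int_{-1/t}^{1/t}|\E e^{i\theta S}|\,d\theta$. It shows that if $M_m$ is unstructured, $v\in\ker M_m$ is a unit vector, $|J|\le c_0n$, and $x$ has independent entries distributed as $\xi$, then
\begin{equation}\label{eq:smallball}
\sup_z\PP_x\Big(\Big|\sum_{j\notin J}v_jx_j-z\Big|\le t\Big)\le Ct\qquad\text{for all }t\ge e^{-c_0n/m}.
\end{equation}

\section{Sampling step I: an initial reduction}\label{sec:sampling1}

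Let $a_1,\dots,a_{400}$ be the solution of the Vandermonde system
\begin{equation}\label{eq:vandermonde}
\sum_la_l=1,\qquad\sum_la_ll^{-i}=0\quad(1\le i\le399).
\end{equation}
This section and the next two are devoted to the following lemma.

\begin{lemma}\label{lem:sampling}
Let $k=\lceil n^{1/11}\rceil$ and $n^{-11}\le\eps\le2\log n$. Then
\[p_M(\eps)=\sum_{l=1}^{400}a_l\,\E\,p_M(\eps,D_{lk})+O(\eps n^{-5/4}).\]
\end{lemma}

Until the end of Section~\ref{sec:sampling3} we fix $\eps$ in this range and fix a regular, unstructured $M_r$. We use the notation of Section~\ref{sec:geometric} with $m=r$, and write $X_1,\dots,X_r$ for the rows of $X$. Since $V^TM_r^+=0$, the weight matrix $I/n$ corresponds to
\[\Sigma_0=B^TB/n=\begin{pmatrix}I&0\\0&(nM_rM_r^T)^{-1}\end{pmatrix}.\]
Let $\cU$ be the set of symmetric matrices $\Sigma$ with $\|\Sigma-\Sigma_0\|_{\HS}\le r^{-2}$. For $\Sigma\in\cU$ we have $\|\Sigma_{11}-I\|\le r^{-2}$, and (R1) gives $\|H\|=O(r^{-2})$. Thus $\eps^2\|H\|=o(1)$, and the objects in \eqref{eq:defs} are defined on all of $\cU$. The key to Lemma~\ref{lem:sampling} is the following smoothing lemma.

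\begin{lemma}\label{lem:smoothing}
There is a bounded smooth function $\Psi\colon\cU\to\R$ such that
\[\PP_X\big(YY^T\not\succ\eps^2W\big)=\Psi(\Sigma)+O(\eps n^{-5/4})\qquad\text{for all }\Sigma\in\cU,\]
and whose $j$th derivative along any directions of Hilbert--Schmidt norm one is $O_j(L^{8j})$ for each $j\ge0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sampling} assuming Lemma~\ref{lem:smoothing}]
By Lemmas~\ref{lem:regular} and~\ref{lem:unstructured}, it suffices to prove the estimate conditionally on $M_r$ as above. Let $b_1,\dots,b_n$ be the rows of $B$. By (R3), $\|b_j\|_2^2\le3r$. For $k\le h\le400k$, the matrix
\[\Delta_h=B^TD_hB-\Sigma_0=\frac1h\sum_{t=1}^h\big(b_{i_t}b_{i_t}^T-\Sigma_0\big)\]
is an average of $h$ independent, identically distributed, centred matrices of Hilbert--Schmidt norm $O(r)$. Hence $\E\|\Delta_h\|_{\HS}=O(rh^{-1/2})$. By the bounded differences inequality, $\|\Delta_h\|_{\HS}\le r^2k^{-1/2}$ with very high probability. In that case $\Sigma_0+\Delta_h\in\cU$ and $L^8\|\Delta_h\|_{\HS}\le n^{-1/30}$.

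We apply Lemmas~\ref{lem:schur} and~\ref{lem:smoothing} and expand $\Psi$ about $\Sigma_0$ to order $399$. The Taylor remainder is $O(n^{-400/30})=O(\eps n^{-2})$. The Taylor polynomial is always $n^{O(1)}$, so the exceptional event contributes a negligible amount. Thus
\begin{equation}\label{eq:taylor}
\E_{D_h}\PP_X\big(M^TM\not\succ\eps^2D_h\big)=\Psi(\Sigma_0)+\sum_{j=1}^{399}\frac1{j!}\,\E\,\nabla^j\Psi(\Sigma_0)[\Delta_h,\dots,\Delta_h]+O(\eps n^{-5/4}).
\end{equation}
Expand the $j$th term as $h^{-j}$ times a sum over $(t_1,\dots,t_j)\in[h]^j$, and group the tuples by the partition of $[j]$ that records which indices agree. A partition with $q$ parts arises from $h(h-1)\cdots(h-q+1)$ tuples, each with the same expectation, which does not depend on $h$. This expectation is zero if $q=j$. So the sum in \eqref{eq:taylor} is a polynomial in $1/h$ of degree at most $399$, with no constant term and with coefficients independent of $h$.

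By \eqref{eq:vandermonde}, this polynomial disappears when we take $h=lk$, multiply by $a_l$ and sum over $l$. What remains is $\Psi(\Sigma_0)+O(\eps n^{-5/4})$. By Lemmas~\ref{lem:schur} and~\ref{lem:smoothing} again, this equals $\PP_X(\s_n(M)\le\eps n^{-1/2})+O(\eps n^{-5/4})$.
\end{proof}

\section{Sampling step II: the characteristic function of \texorpdfstring{$(Y,W)$}{(Y,W)}}\label{sec:sampling2}

We now show that the characteristic function of $(Y,W)$ is tiny at all frequencies between a small power of $n$ and $n^{4/3}$. It is essential that this range extends beyond $n$. We write $\la A,A'\ra=\tr(A^TA')$.

\begin{lemma}\label{lem:charfn}
Let $\Sigma\in\cU$. Let $\Theta$ and $T$ be real $r\times r$ matrices, with $T$ symmetric, $\|\Theta\|_{\max}\le n^{30}$ and $\|T\|_{\max}\le n^{4/3}$. If $\|T\|_{\max}\ge L^3$ or $\|\Theta\|_{\max}\ge L^6$, then
\[\big|\E_X\,e^{i\la\Theta,Y\ra+i\la T,W\ra}\big|\le Ce^{-cL}.\]
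\end{lemma}

The proof uses only three properties of $Q$.

\begin{lemma}\label{lem:Q}
For $\Sigma\in\cU$, the matrix $Q$ is positive semidefinite with $\tr Q\le1$, it satisfies $\|M_rQ\|_{\HS}\le n^{-1/2}$, and it has at least $L$ eigenvalues that are at least $cL^{-2}$.
\end{lemma}

\begin{proof}
The eigenvalues of $(I-\eps^2H)^{-1}$ lie in $[1/2,2]$. By (R3) and $\|\Sigma_{12}\|_{\HS}\le r^{-2}$, we have $\|R\|_{\HS}^2=O(n/r)$. This gives the first claim. Since $M_rR=I$, it gives the second as well. Finally, $V^TM_r^+=0$ implies $R^TR\succeq(M_r^+)^TM_r^+$. By (R2), $M_r^+$ has at least $L$ singular values that are at least $cn^{1/2}/L$, and so the same is true of $R$.
\end{proof}

When $T$ is large we decouple the quadratic form, a method that goes back to G\"otze \cite{Got79} and was brought to random matrices by Costello, Tao and Vu \cite{CTV06}. The resulting linear form has an approximate kernel vector of $M_r$ as its coefficient vector.

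\begin{proof}[Proof of Lemma~\ref{lem:charfn} when $\|T\|_{\max}\ge L^3$]
Choose $a,b$, possibly equal, with $|T_{ab}|\ge L^3$. Let $\Pi$ be the projection onto the span of the top $L$ eigenvectors of $Q$. By averaging, there is $J\subset[n]$ with $|J|=\lfloor c_0n\rfloor$ and $\sum_{j\in J}\Pi_{jj}\ge c_0L/2$.

Condition on all entries of $X$ outside the two disjoint groups $(X_{ai})_{i\notin J}$ and $(X_{bj})_{j\in J}$. The phase is then the sum of a function of the first group, a function of the second group, and the bilinear term $2T_{ab}\sum_{i\notin J,\,j\in J}X_{ai}Q_{ij}X_{bj}$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:decoupled}
\big|\E_X\,e^{i\la\Theta,Y\ra+i\la T,W\ra}\big|^4\le\E_x\prod_{j\notin J}\big|\E e^{iy_j\xi}\big|^2,\qquad\text{where }y=2T_{ab}Qx.
\end{equation}
Here $x$ vanishes outside $J$, and its coordinates in $J$ are independent and distributed as the difference of two independent copies of $\xi$.

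By Theorem~\ref{thm:HW} and Lemma~\ref{lem:Q}, outside an event of probability $Ce^{-cL}$ we have
\[\|\Pi x\|_2\ge cL^{1/2},\qquad\|Qx\|_2\le L^{1/2},\qquad\|M_rQx\|_2\le(L/n)^{1/2}.\]
The first inequality implies $\|Qx\|_2\ge L^{-2}$. Therefore $L\le\|y\|_2\le n^2$ and
\[\|M_ry\|_2\le2|T_{ab}|(L/n)^{1/2}\le\min\big\{L^{5/2}n^{-1/2}\|y\|_2,\ 2L^{1/2}n^{5/6}\big\}.\]
So $y$ satisfies \eqref{eq:admissible}, and by \eqref{eq:unstructured} the product in \eqref{eq:decoupled} is at most $e^{-c_0L^2}$.
\end{proof}

When $T$ is small we approximate $e^{i\la T,W\ra}$ by a polynomial of low degree and use the oscillation of the linear term.

\begin{proof}[Proof of Lemma~\ref{lem:charfn} when $\|T\|_{\max}<L^3$]
In this case $\|\Theta\|_{\max}\ge L^6$. Put $t=L^4$ and $N=L^{10}$. The Laguerre polynomials satisfy
\[\sum_{j\ge0}z^j\mathcal L_j(w)=(1-z)^{-1}e^{-wz/(1-z)}\quad(|z|<1),\qquad|\mathcal L_j(w)|\le e^{w/2}\quad(w\ge0);\]
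see \cite[(5.1.9) and (7.21.3)]{Sze75}. Take $z=-it/(1-it)$, so that $|z|\le e^{-1/(4t^2)}$ and $|1-z|\le1$. The polynomial $\pi(w)=(1-z)\sum_{j\le N}z^j\mathcal L_j(w)$ then satisfies
\begin{equation}\label{eq:laguerre}
|e^{itw}-\pi(w)|\le Ct^2e^{-N/(4t^2)}e^{w/2}\le e^{-L}e^{w/2}\qquad(w\ge0).
\end{equation}

Let $T=T_+-T_-$ be the decomposition of $T$ into positive and negative parts, and put $w_\pm=t^{-1}\la T_\pm,XQX^T\ra\ge0$. Then $\la T,W\ra$ differs from $t(w_+-w_-)$ by a constant. Since $\|T\|\le rL^3$, we have $w_++w_-\le(r/L)\sum_aX_a^TQX_a$. Each $X_a^TQX_a$ has subexponential norm $O(1)$, by Theorem~\ref{thm:HW} and Lemma~\ref{lem:Q}, and so $\E e^{w_++w_-}\le2$. By \eqref{eq:laguerre}, we may therefore replace $e^{it(w_+-w_-)}$ with $\pi(w_+)\overline{\pi(w_-)}$ at a cost of $O(e^{-L})$.

This product is a polynomial of degree at most $4N$ in the entries of $X$, and the absolute values of its coefficients sum to $n^{O(N)}$. Fix one of its monomials. The expectation of this monomial times $e^{i\la\Theta,Y\ra}$ factorizes over the entries of $X$. The entries that occur in the monomial contribute at most $n^{O(N)}$ in total. Let $\Theta_a$ be a row of $\Theta$ with $\|\Theta_a\|_2\ge L^6$. The coefficient of $X_a$ in $\la\Theta,Y\ra$ is $y=V\Sigma_{11}^{-1/2}\Theta_a$, which lies in $\ker M_r$ and has $L^6/2\le\|y\|_2\le n^{31}$. By \eqref{eq:unstructured}, the entries of $X_a$ that do not occur in the monomial contribute at most $e^{-c_0L^{12}/4}$. All other entries contribute at most $1$. Summing over monomials gives $\exp(O(L^{10}\log n)-c_0L^{12}/4)\le e^{-L}$.
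\end{proof}

\section{Sampling step III: proof of the smoothing lemma}\label{sec:sampling3}

Regard $Z=Z(\Sigma)=(Y,W)$ as a point of $\R^d$, where $d=r^2+r(r+1)/2=O(\log^8n)$, using as coordinates the entries of $Y$ and the entries of $W$ on and above the diagonal. Let $\cN\in\R^d$ be independent of $X$ and have independent coordinates, distributed as $n^{-30}\nu$ in the $Y$-positions and as $n^{-4/3}\nu$ in the $W$-positions. Let $f$ be the density of $(Y',W')=Z+\cN$, and put
\[\Omega=\{(y,w):yy^T\not\succ\eps^2w\}\subset\R^d.\]
Note that neither $\Omega$ nor $\cN$ depends on $\Sigma$. The estimates below are uniform over $\Sigma\in\cU$.

\subsection{Removing the high frequencies}
Call $u\in L^1(\R^d)$ \emph{band-limited} if $\wh u$ is supported in $[-2L^6,2L^6]^d$. Bernstein's inequality in $L^1$, applied in the $i$th variable, shows that such a function satisfies
\begin{equation}\label{eq:bernstein}
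\|\partial_iu\|_1\le CL^6\|u\|_1 .
\end{equation}

\begin{lemma}\label{lem:bandlimited}
We have $f=f_0+f_1$, where $f_0$ is band-limited and $\|f_1\|_1$ is negligible. In particular $\|f_0\|_1\le2$.
\end{lemma}

\begin{proof}
Fix an even Schwartz function $\psi$ with $\one_{[-1,1]}\le\wh\psi\le\one_{[-2,2]}$, and let $f_0$ be the convolution of $f$ with $\prod_iL^6\psi(L^6z_i)$. Because of the noise, $\wh f$ vanishes unless the $Y$-frequencies are at most $n^{30}$ and the $W$-frequencies are at most $n^{4/3}$. By Lemma~\ref{lem:charfn}, $|\wh f|\le Ce^{-cL}$ outside $[-L^6,L^6]^d$. So Fourier inversion gives $\|f_1\|_\infty\le n^{O(d)}e^{-cL}$. Since $\E\|Z+\cN\|_2\le n$, we also have $\int\|z\|_2|f_1(z)|\,dz\le n^{O(d)}$. Splitting $\R^d$ at radius $e^{\sqrt L}$, we obtain
\[\|f_1\|_1\le n^{O(d)}\big(e^{d\sqrt L-cL}+e^{-\sqrt L}\big),\]
which is negligible.
\end{proof}

\subsection{The effect of the noise}
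We next check that adding $\cN$ costs little, even relative to $\eps$.

\begin{lemma}\label{lem:noise}
We have $\PP(Z\in\Omega)=\PP(Z+\cN\in\Omega)+O(\eps n^{-5/4})$.
\end{lemma}

\begin{proof}
Define the non-decreasing function $q(s)=\PP((Y',W'+sI)\in\Omega)$ and put $s_0=Ln^{-4/3}$. With very high probability,
\[\|Y'Y'^T-YY^T\|\le n^{-29}\le\eps^2n^{-7},\qquad\|W'-W\|\le s_0/2,\qquad\|W\|\le r^2.\]
Thus, up to negligible errors, both probabilities in the lemma lie between $q(-s_0)$ and $q(s_0)$.

We first bound $q$ crudely. For $|s|\le1$, the same inequalities show that $q(s)\le\PP(\s_r(Y)\le2r\eps)$ up to a negligible error. If $\s_r(Y)\le2r\eps$, then some row $Y_a$ lies within $2r^{3/2}\eps$ of the span of the other rows. Condition on those rows and choose a unit vector $\theta$ orthogonal to them. Then $\la Y_a,\theta\ra=\la X_a,V\Sigma_{11}^{-1/2}\theta\ra$, and $V\Sigma_{11}^{-1/2}\theta$ is a kernel vector of norm at least $1/2$. By \eqref{eq:smallball} and a union bound over $a$, we get $q(s)=O(r^{5/2}\eps)$.

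Now let $q_0(s)=\int_\Omega f_0(y,w-sI)\,dy\,dw$. By Lemma~\ref{lem:bandlimited}, $q-q_0$ is negligible, so $|q_0|\le\eps L$ on $[-1,1]$. By \eqref{eq:bernstein}, $|q_0^{(j)}|\le2(CrL^6)^j\le L^{7j}$ for $j\ge1$. On an interval of length $h$ we have the standard interpolation inequality
\[\sup|q_0'|\le C_j\big(h^{-1}\sup|q_0|+h^{j-1}\sup|q_0^{(j)}|\big).\]
Taking the interval centred at $0$, with $h=L^{-8}$ and $j=12000$, gives $|q_0'|=O(\eps L^9+L^{8-j})=O(\eps L^9)$ on $[-s_0,s_0]$. Hence $q(s_0)-q(-s_0)=O(\eps L^{10}n^{-4/3})=O(\eps n^{-5/4})$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:smoothing}}
Let $\Gamma$ denote convolution with the $N(0,L^{-14}I_d)$ density, let $K=30000$, and define
\[\phi=\one_\Omega-(1-\Gamma)^K\one_\Omega,\qquad\Psi(\Sigma)=\E\,\phi\big(Z(\Sigma)+\cN\big).\]
If $u$ is band-limited, then so is $(1-\Gamma)u$, and \eqref{eq:bernstein} gives
\[\|(1-\Gamma)u\|_1\le L^{-7}\sum_i\|\partial_iu\|_1\le L^{-1/2}\|u\|_1.\]
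Since $\Gamma$ is self-adjoint, it follows that
\[\big|\PP(Z+\cN\in\Omega)-\Psi(\Sigma)\big|\le\|(1-\Gamma)^Kf\|_1\le2L^{-K/2}+2^K\|f_1\|_1=O(n^{-15}).\]
Together with Lemma~\ref{lem:noise}, this proves the required approximation.

It remains to bound the derivatives of $\Psi$. The function $\phi$ is a fixed linear combination of $\Gamma\one_\Omega,\dots,\Gamma^K\one_\Omega$. So its $j$th derivatives along unit vectors are $O_j(L^{7j})$, with no dependence on $d$. Next,
\[Y=(XV)\Sigma_{11}^{-1/2}\qquad\text{and}\qquad n^{-1/2}XR=n^{-1/2}XM_r^+-(XV)\Sigma_{11}^{-1}\Sigma_{12}.\]
On $\cU$, the matrices $\Sigma_{11}^{-1/2}$, $\Sigma_{11}^{-1}$ and $(I-\eps^2H)^{-1}$ are given by power series in matrices of norm $o(1)$. Therefore the $j$th derivatives of $\Sigma\mapsto Z(\Sigma)$, along directions of Hilbert--Schmidt norm one, have Euclidean norm $O_j((1+\eps^2)^j\Lambda^2)$, where $\Lambda=1+n^{-1/2}\|XB\|_{\HS}$. By (R3), $\|B\|_{\HS}^2\le3rn$, and so $\E\Lambda^p=O_p(r^p)$ for every $p$ by Theorem~\ref{thm:HW}. The chain rule now bounds the $j$th derivatives of $\Psi$ by $O_j(L^{7j}(\log n)^{O(j)})=O_j(L^{8j})$. \qed

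\section{An Edgeworth replacement step}\label{sec:edgeworth}

Call a weight matrix \emph{sparse} if all of its non-zero entries lie in $[n^{-1/11}\log^{-2}n,\ n^{-1/11}\log^2n]$. In this section we prove the following.

\begin{lemma}\label{lem:replacement}
If $D$ is a sparse weight matrix and $n^{-10}\le\eps\le\log n$, then
\[p_M(\eps,D)=p_G(\lambda_n\eps,D)+\tO(\eps n^{-12/11}).\]
\end{lemma}

Let $m$ be the number of non-zero entries of $D$, so that $m$ is within a factor $\log^2n$ of $n^{1/11}$. Throughout the section we fix a regular, unstructured $M_m$. We write $V_1,\dots,V_n\in\R^m$ for the rows of $V$, so that $\la V_i,V_j\ra=P_{ij}$. We let $\gamma$ be the standard Gaussian density on $\R^m$.

\subsection{The density of one row}
For $z\in\mathbb C^m$, using the bilinear dot product, define
\[S_p(z)=\sum_{j=1}^n(V_j\cdot z)^p\qquad\text{and}\qquad u(z)=\frac{\kappa}{24}S_4(z)+\frac{\kappa_3^2}{72}S_3(z)^2.\]
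Let $x\in\R^n$ have independent entries distributed as $\xi$, put $\eta=n^{-40}$, and let $f$ be the density of $V^Tx+\eta g$. Put $R_0=m^{1/2}\log n$.

\begin{lemma}\label{lem:density}
For $\|y\|_2\le R_0$ we have $u(\nabla)\gamma(y)=\tO(m^4/n)\gamma(y)$ and
\[\tfrac12\big(f(y)+f(-y)\big)=\big(1+\tO(m^8/n^2)\big)\gamma(y)+u(\nabla)\gamma(y).\]
\end{lemma}

\begin{proof}
Let $\Phi(z)=\E e^{z\cdot(V^Tx+\eta g)}$. Apply Fourier inversion to $w\mapsto e^{y\cdot w}f(w)$ at $w=y$. Writing $z=y+i\theta$, this gives
\begin{equation}\label{eq:inversion}
\frac{f(y)}{\gamma(y)}=\int_{\R^m}\Phi(z)e^{-z\cdot z/2}\gamma(\theta)\,d\theta .
\end{equation}
Suppose first that $\|\theta\|_2\le R_0$. By (R3), $|V_j\cdot z|=\tO(mn^{-1/2})$, while $\sum_j|V_j\cdot z|^2=\tO(m)$. Hence $\sum_j|V_j\cdot z|^p=\tO(m^{p-1}n^{1-p/2})$ for each fixed $p\ge2$. Expanding the cumulant generating function of $\xi$ and using $S_2(z)=z\cdot z$, we get
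\begin{equation}\label{eq:cumulants}
\Phi(z)e^{-z\cdot z/2}=\exp\Big(\frac{\kappa_3}6S_3(z)+\frac\kappa{24}S_4(z)+\frac{\kappa_5}{120}S_5(z)+\tO(m^5/n^2)\Big).
\end{equation}
The average of the right hand side at $z$ and $-z$ is $1+u(z)+\tO(m^8/n^2)$, and $u(z)=\tO(m^4/n)$.

Now suppose that $\|\theta\|_2>R_0$. By \eqref{eq:cumulants}, $\Phi(y)e^{-\|y\|_2^2/2}\le2$, so the integrand in \eqref{eq:inversion} has modulus at most $2|\Phi(z)|/\Phi(y)$. This ratio is always at most $e^{-\eta^2\|\theta\|_2^2/2}$. If $\|\theta\|_2\le n^{41}$, then it is also at most $\exp(-c_0\min\{\|\theta\|_2^2,n\})$, by \eqref{eq:unstructured} applied to the kernel vector $V\theta$ with $s=Vy$. So this range contributes at most $C^me^{-c_0R_0^2/2}+n^{O(m)}e^{-c_0n}$, which is negligible. The integral of $(1+|u(z)|)\gamma(\theta)$ over the same range is negligible too.

To finish, average \eqref{eq:inversion} over $\pm y$, substituting $\theta\mapsto-\theta$ in the term with $-y$. Then use the Hermite identity $\gamma(y)\int u(y+i\theta)\gamma(\theta)\,d\theta=u(-\nabla)\gamma(y)$ and the fact that $u$ is even.
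\end{proof}

\subsection{Averaging over rotations}
We know little about the polynomial $u$ itself, but we will only need its average over the orthogonal group.

\begin{lemma}\label{lem:rotation}
The average of $u(Oz)$ over $O\in O(m)$ is $\alpha_2(z\cdot z)^2+\alpha_3(z\cdot z)^3$, where
\[\alpha_2=\frac{\kappa}{8n}+\tO\Big(\frac1{mn}\Big)\qquad\text{and}\qquad\alpha_3=O\Big(\frac1{mn}\Big).\]
\end{lemma}

\begin{proof}
The average of a homogeneous polynomial $h$ of degree $2j$ is $(z\cdot z)^j\,\E h(g)/\E\|g\|_2^{2j}$. Since $\tr P=m$, (R3) gives
\[\E S_4(g)=3\sum_jP_{jj}^2=\frac{3m^2}n+3\sum_j\Big(P_{jj}-\frac mn\Big)^2=\frac{3m^2}{n}+\tO\Big(\frac mn\Big).\]
Dividing by $\E\|g\|_2^4=m(m+2)$ gives the value of $\alpha_2$. Next, by Wick's formula,
\[\E S_3(g)^2=6\sum_{i,j}P_{ij}^3+9\sum_{i,j}P_{ii}P_{ij}P_{jj}.\]
The first sum is at most $2m^2/n$ in absolute value, because $|P_{ij}|\le2m/n$ and $\sum_{i,j}P_{ij}^2=m$. The second is at most $\sum_jP_{jj}^2=O(m^2/n)$, because $P$ is a projection. Dividing by $\E\|g\|_2^6\ge m^3$ gives the bound on $\alpha_3$.
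\end{proof}

\subsection{Proof of Lemma~\ref{lem:replacement}}
Let $d\in\R^m$ list the non-zero entries of $D$, and let $t=s\eps^2d$ for some $s\in[1/2,2]$. We begin with some estimates on the function $\cG$ from \eqref{eq:cG}. Put $\varrho=(\sum_bt_bg_b^2)^{1/2}$. As $D$ is sparse and $\eps\le\log n$, we have $t_a=\tO(\eps/m)$ and $\varrho=\tO(\eps m^{-1/2})\|g\|_2$. Moreover, for $1\le i\le3$,
\[|t_a^i\partial_a^i\varrho|\le\varrho\,\big(t_ag_a^2/\varrho^2\big)^i=\tO(1)\,\varrho\,\big(g_a^2/\|g\|_2^2\big)^i,\]
where $\partial_a=\partial/\partial t_a$. The $p$th moment of $g_a^2/\|g\|_2^2$ is $O_p(m^{-p})$. Differentiating \eqref{eq:cG} under the expectation therefore gives
\begin{equation}\label{eq:G-derivatives}
t_a^i\partial_a^i\cG(t)=\tO(\eps m^{-i})\quad(1\le i\le3),\qquad\frac{d^i}{ds^i}\cG(s\eps^2d)=\tO(\eps)\quad(0\le i\le2).
\end{equation}

Since $M$ and $M^T$ have the same law, which is invariant under permutations of the rows, we may compute $p_M(\eps,D)$ using Lemma~\ref{lem:sparse-reduction}. By Lemmas~\ref{lem:regular} and~\ref{lem:unstructured}, it is enough to do so conditionally on $M_m$ as above. Let $Y'=XV+\eta G'$, where $G'$ is an independent $m\times m$ standard Gaussian matrix. The rows of $Y'$ are independent with density $f$. Put
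\[\Omega_t=\{y\in\R^{m\times m}:yy^T\not\succ\diag(t)\}.\]
With very high probability $\|Y'Y'^T-(XV)(XV)^T\|\le n^{-39}$, whereas $\eps^2d_a\ge n^{-21}$ for all $a$. So, up to negligible errors, the probability we want lies between the values of $\PP(Y'\in\Omega_t)$ at $s=1-n^{-2}$ and $s=1+n^{-2}$. By \eqref{eq:G-derivatives} and Lemma~\ref{lem:gaussian}, it now suffices to prove for these two values of $s$ that
\begin{equation}\label{eq:goal}
\PP(Y'\in\Omega_t)=\cG(t)+\frac\kappa n\sum_at_a\partial_a\cG(t)+\tO(\eps n^{-12/11}).
\end{equation}
Indeed, $\lambda_n^2=1+\kappa/n+O(n^{-2})$, so the two main terms add up to $\cG(\lambda_n^2\eps^2d)+\tO(\eps n^{-2})$.

The set $\Omega_t$ is invariant under changing the sign of any one row. So we may replace the density of each row by $(f(y)+f(-y))/2$. Rows of norm greater than $R_0$ have negligible mass under $f$, $\gamma$ and $|u(\nabla)\gamma|$. Multiplying the $m$ expansions from Lemma~\ref{lem:density}, and noting that $m^5/n=n^{-6/11+o(1)}$, we obtain
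\begin{equation}\label{eq:product}
\PP(Y'\in\Omega_t)=\big(1+\tO(m^{10}/n^2)\big)\cG(t)+\sum_{a=1}^m\int_{\Omega_t}u(\nabla_a)\gamma^{\otimes m}
\end{equation}
up to a negligible error, where $\nabla_a$ acts on the $a$th row.

Both $\Omega_t$ and $\gamma^{\otimes m}$ are invariant under $y\mapsto yO$ for $O\in O(m)$. By Lemma~\ref{lem:rotation}, we may thus replace $u(\nabla_a)$ in \eqref{eq:product} by $\alpha_2\Delta_a^2+\alpha_3\Delta_a^3$, where $\Delta_a$ is the Laplacian in the $a$th row. The $N(0,\tau I)$ density solves the heat equation $2\partial_\tau=\Delta$, and giving the $a$th row variance $\tau$ has the same effect on the probability of $\Omega_t$ as dividing $t_a$ by $\tau$. Hence, by Lemma~\ref{lem:gaussian},
\[\int_{\Omega_t}\Delta_a^j\gamma^{\otimes m}=2^j\,\frac{d^j}{d\tau^j}\Big|_{\tau=1}\cG(t_1,\dots,t_a/\tau,\dots,t_m).\]
By \eqref{eq:G-derivatives}, this is $\tO(\eps/m)$ for $j=3$. For $j=2$ it equals
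\[8t_a\partial_a\cG(t)+4t_a^2\partial_a^2\cG(t)=8t_a\partial_a\cG(t)+\tO(\eps/m^2).\]
So the sum in \eqref{eq:product} is $(\kappa/n)\sum_at_a\partial_a\cG(t)+\tO(\eps/(mn))$. Both $m^{10}/n^2$ and $1/(mn)$ are $\tO(n^{-12/11})$, and $\cG(t)=\tO(\eps)$. This proves \eqref{eq:goal}. \qed

\section{A rescaling step}\label{sec:rescaling}

In this section we show that $p_M$ is essentially linear at very small scales.

\begin{lemma}\label{lem:rescaling}
There is a number $\beta\ge0$, depending only on $n$ and $\xi$, such that for all $0\le\eps\le n^{-10}$,
\[p_M(\eps)=\big(1+O(n^{-11/10})\big)\beta\eps+O(\eps n^{-3/2}+e^{-cn}).\]
\end{lemma}

Put $T=e^{c_0n/10}$. It suffices to treat $\eps\ge T^{-1/4}$. Indeed, the case $\eps=n^{-10}$ then shows that $\beta=O(n^{10})$, and smaller $\eps$ follow by monotonicity after decreasing $c$.

Let $X$ now be the last row of $M$, and suppose that $M_1$ has full row rank. Let $v$ be a unit kernel vector of $M_1$. Put $s_i=n^{1/2}\s_{n-i}(M_1)$ for $1\le i<n$, and let $v_i$ be corresponding orthonormal right singular vectors. For $\eps<s_1$, Lemma~\ref{lem:schur} with $m=1$ and $D=I/n$ says that
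\begin{equation}\label{eq:one-row}
\s_n(M)\le\eps n^{-1/2}\quad\Longleftrightarrow\quad|\la v,X\ra|\le\eps\chi_\eps,\qquad\text{where}\quad\chi_\eps^2=\frac1n+\sum_{i=1}^{n-1}\frac{\la v_i,X\ra^2}{s_i^2-\eps^2}.
\end{equation}
We freely assume that $\|X\|_2\le2n^{1/2}$, which fails with probability $O(e^{-cn})$.

\subsection{Discarding atypical matrices}
Call $M_1$ \emph{good} if it is regular and unstructured and $s_1\ge n^{-2}$. This notion does not depend on $\eps$.

\begin{lemma}\label{lem:good}
We have $\PP(\s_n(M)\le\eps n^{-1/2}\text{ and }M_1\text{ is not good})=O(\eps n^{-3/2}+e^{-cn})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unstructured}, we may assume that $M_1$ is unstructured. If $s_1\ge2\eps$, then $\chi_\eps\le Cn^{1/2}(1+1/s_1)$. So \eqref{eq:one-row} and \eqref{eq:smallball} give
\[\PP_X\big(\s_n(M)\le\eps n^{-1/2}\big)\le C\min\{1,\eps n^{1/2}(1+1/s_1)\}+O(e^{-cn}),\]
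and this bound is trivial if $s_1<2\eps$. By Lemma~\ref{lem:regular}, irregular matrices with $s_1\ge n^{-2}$ contribute a negligible multiple of $\eps$, plus $O(e^{-cn})$. By Theorem~\ref{thm:RV}, $\PP(s_1\le t)\le Ct^2+e^{-cn}$. Hence, for $b=2\eps n^{1/2}$,
\[\E\big[\min\{1,b/s_1\}\one(s_1<n^{-2})\big]\le\int_0^1\PP\big(s_1\le\min\{b/x,n^{-2}\}\big)\,dx\le2Cbn^{-2}+e^{-cn}.\qedhere\]
\end{proof}

\subsection{Truncating and smoothing the width}
Fix a good $M_1$. Then $\chi_\eps=(1+O(n^{-16}))\chi_0$ and $\chi_\eps\le n^3/2$. Put $m=\lfloor n^{3/4}\rfloor$ and $\eta=n^{-10/9}$, and define
\[U=\big(\la v_i,X\ra/s_i\big)_{i\le m},\qquad A=\sum_{i>m}s_i^{-2}v_iv_i^T,\qquad\wt\chi(u)^2=\frac1n+\|u\|_2^2+\tr A.\]
Thus $\chi_0^2=\wt\chi(U)^2+X^TAX-\tr A$. By (R1), $\tr A\le1$ and $\|A\|_{\HS}=O(n^{-9/8})$. Let $\nu_0$ and the coordinates of $\cN\in\R^m$ be independent copies of $\nu$, independent of $X$. Set
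\[Y'=\la v,X\ra+\nu_0/T,\qquad U'=U+\eta\cN,\qquad q(t)=\PP\big(|Y'|\le t\wt\chi(U')\text{ and }\|U'\|_2\le n^3\big).\]

\begin{lemma}\label{lem:sandwich}
Up to errors $O(\eps n^{-2}+e^{-cn})$, the probability $\PP_X(\s_n(M)\le\eps n^{-1/2})$ lies between $q((1-n^{-11/10})\eps)$ and $q((1+n^{-11/10})\eps)$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log^5n\rceil$ and let $\Pi$ be the projection onto the span of $v_1,\dots,v_\ell$. Let $\cT$ be the event that
\[|X^TA'X-\tr A'|\le\|A'\|_{\HS}\log^2n\ \text{ for }A'\in\{A,\Pi\},\qquad|\la U,\cN\ra|\le L\|U\|_2,\qquad\|\cN\|_2^2\le n.\]
On $\cT$ we have $\|\Pi X\|_2\ge1$, so (R2) gives $\chi_0\ge\|U\|_2\ge1/s_\ell\ge c\log^{-5}n$. It follows that on $\cT$ we have $\|U'\|_2\le n^3$ and
\[\big|\wt\chi(U')^2-\chi_0^2\big|\le2\eta L\chi_0+\eta^2n+\tO(n^{-9/8})=o(n^{-11/10})\chi_0^2 .\]
Also, $|\nu_0|/T\le T^{-1/2}\le\eps T^{-1/4}$ except with probability $O(1/T)$. When this and $\cT$ both hold, the three events being compared are nested as claimed, by \eqref{eq:one-row}. Even if $\cT$ fails, each of them implies $|\la v,X\ra|\le3\eps n^3$. So it is enough to show that $\PP(|\la v,X\ra|\le t\text{ and }\cT^c)$ is a negligible multiple of $t=3\eps n^3$.

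The two conditions involving $\cN$ hold with very high probability for every fixed $X$, by the Marcinkiewicz--Zygmund and Markov inequalities. For these the claim follows from \eqref{eq:smallball}.

For the quadratic forms, partition $[n]$ into $O(1)$ sets of size at most $c_0n/2$, and split $A'$ into the corresponding $O(1)$ blocks. If the condition on $A'$ fails, then the quadratic form of one block deviates from its mean by at least $c\|A'\|_{\HS}\log^2n$. This event has negligible probability by Theorem~\ref{thm:HW}, and it depends on at most $c_0n$ coordinates of $X$. Condition on these coordinates and apply \eqref{eq:smallball} to the others.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rescaling}}
The pair $(Y',U')$ has the density
\[f(y,u)=\frac1{2\pi}\int_{-T}^Te^{-i\theta y}\,\wh\rho(\theta/T)\,\Phi(\theta,u)\,d\theta,\qquad\Phi(\theta,u)=\E_X\Big[e^{i\theta\la v,X\ra}\prod_{j\le m}\frac1\eta\rho\Big(\frac{u_j-U_j}\eta\Big)\Big].\]
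Here $\Phi(0,\cdot)$ is the density of $U'$, and $|\Phi(\theta,u)|\le\Phi(0,u)$. By Fourier inversion in $u$,
\[|\Phi(\theta,u)|\le\eta^{-m}\sup_{\|\omega\|_\infty\le1/\eta}\big|\E_Xe^{i\la b,X\ra}\big|,\qquad\text{where }b=\theta v+\sum_{j\le m}\omega_jv_j/s_j.\]
If $n^{1/2}\le|\theta|\le T$, then $n^{1/2}\le\|b\|_2\le e^{c_0n}$ and $\|M_1b\|_2=n^{-1/2}\|\omega\|_2\le n^{71/72}$. So $b$ satisfies \eqref{eq:admissible}, and \eqref{eq:unstructured} gives $|\Phi(\theta,u)|\le\eta^{-m}e^{-c_0n}$. Consequently
\[|\partial_yf(y,u)|\le n\,\Phi(0,u)+T^2\eta^{-m}e^{-c_0n}.\]
The ball $\{\|u\|_2\le n^3\}$ has volume at most $e^{o(n)}$, and $\wt\chi\le2n^3$ on it. Integrating over $|y|\le t\wt\chi(u)$ and then over this ball, we find that
\[q(t)=\beta(M_1)\,t+O(t^2n^7),\qquad\text{where}\quad\beta(M_1)=2\int_{\|u\|_2\le n^3}\wt\chi(u)f(0,u)\,du.\]
For $t\le2\eps$ the error is $O(\eps n^{-3})$. By Lemmas~\ref{lem:good} and~\ref{lem:sandwich}, the conclusion holds with $\beta=\E[\beta(M_1)\one(M_1\text{ is good})]$. \qed

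\section{Proof of Theorem~\ref{thm:main} and its consequences}\label{sec:final}

By Lemma~\ref{lem:gaussian}, with $g\in\R^n$,
\begin{equation}\label{eq:pG}
p_G(t)=1-e^{-t^2/2}\,\E\exp\big(-t\,n^{-1/2}\|g\|_2\big).
\end{equation}
In particular, $p_G(t)\ge c\min\{t,1\}$, and $p_G(t)=\mu_nt+O(t^2)$, where $\mu_n=n^{-1/2}\E\|g\|_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $n^{-10}\le\eps\le\log n$. With very high probability, no index is sampled more than $\log n$ times in \eqref{eq:Dk}, and then $D_{lk}$ is sparse for each $l\le400$. We apply Lemma~\ref{lem:sampling} to $M$, then Lemma~\ref{lem:replacement}, and then Lemma~\ref{lem:sampling} to $G$ at the scale $\lambda_n\eps$. This gives
\begin{equation}\label{eq:middle}
p_M(\eps)=\sum_la_l\,\E\,p_G(\lambda_n\eps,D_{lk})+\tO(\eps n^{-12/11})=p_G(\lambda_n\eps)+\tO(\eps n^{-12/11}).
\end{equation}
Since $12/11>13/12$, the error is $O(n^{-13/12})\,p_G(\lambda_n\eps)$, as required.

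If $\eps>\log n$, then by monotonicity, \eqref{eq:pG} and \eqref{eq:middle}, both $p_M(\eps)$ and $p_G(\lambda_n\eps)$ are $1-O(n^{-13/12})$.

Finally, comparing Lemma~\ref{lem:rescaling} with \eqref{eq:middle} at $\eps=n^{-10}$ shows that $\beta=\lambda_n\mu_n+O(n^{-13/12})$. For $\eps<n^{-10}$, Lemma~\ref{lem:rescaling} then gives $p_M(\eps)=p_G(\lambda_n\eps)+O(\eps n^{-13/12}+e^{-cn})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expansion}]
Write $n^{-1/2}\|g\|_2=1+x$. Then
\[\E x=-\frac1{4n}+O(n^{-2}),\qquad\E x^2=\frac1{2n}+O(n^{-2}),\qquad\E|x|^3=O(n^{-3/2}).\]
Since $F'(t)=(1+t)e^{-t-t^2/2}$, a Taylor expansion in \eqref{eq:pG} gives
\[p_G(t)=F(t)-\frac{tF'(t)}{4n}+O\big(\min\{t,1\}n^{-3/2}\big).\]
Substitute $t=\lambda_n\eps$, note that $\kappa/2-1/4=(2\,\E\xi^4-7)/4$, and apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
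We may assume that $\eps\le1$. On $[0,1]$ we have $1-t\le e^{-t-t^2/2}$ and $1+t\le e^t$. So $\max\{1-t^2,e^{-3/2}\}\le F'(t)\le1$, and therefore $\eps-\eps^3/3\le F(\eps)\le\eps$.

If $\E\xi^4<7/2$, then the second term in Corollary~\ref{cor:expansion} is at most $-c'\eps/n$ for some $c'=c'(\xi)>0$. For large $n$ it absorbs the error $O(\eps n^{-13/12})$, which proves the first statement.

If $\E\xi^4>7/2$, then that term is at least $c'\eps/n$. For $c$ small enough and $e^{-cn}\le\eps\le cn^{-1/2}$, the loss $\eps^3/3$ and the two error terms together amount to at most half of this. This proves the lower bound in the second statement. Taking $\eps=1/n$ shows that \eqref{eq:ST} fails.
\end{proof}

\appendix

\section{Regularity of the exposed rows}\label{app:regular}

\begin{proof}[Proof of Lemma~\ref{lem:regular}]
By Theorem~\ref{thm:RV} and a union bound, with very high probability every $M_h$ with $h\ge1$ has full row rank, and $\s_{n-i}(M_i)\ge c_1in^{-1/2}$ for all $i\ge\log^2n$. We may assume that $c_1\le1$. Adding rows does not decrease singular values, so (R1) follows.

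Next let $\frac12\log^4n\le h\le n/2$. The $j$th diagonal entry of $(M_hM_h^T)^{-1}$ is the inverse square of the distance from the $j$th row to the span of the other rows. This span has codimension $h+1$. By Theorem~\ref{thm:HW}, with very high probability all of these distances are $(h+1)^{1/2}+O(\log n)$. Therefore
\begin{equation}\label{eq:neg-moment}
\|M_h^+\|_{\HS}^2=\big(1+O(h^{-1/2}\log n)\big)\frac{n-h}{h+1}.
\end{equation}

To prove (R2), fix $i$ in the stated range and put $h=\lceil12i/c_1^2\rceil$. Since $\s_j(M_h)\ge\s_j(M_{2h})$ for $j\le n-2h$, equation \eqref{eq:neg-moment} gives
\[\sum_{j=n-2h+1}^{n-h}\s_j(M_h)^{-2}\ge\|M_h^+\|_{\HS}^2-\|M_{2h}^+\|_{\HS}^2\ge\frac n{3h}.\]
Each of the $h$ terms is at most $n/(c_1h)^2$, so at least $c_1^2h/6\ge2i$ of them are at least $n/(6h^2)$. The corresponding right singular vectors and $\ker M_h$ span a space of dimension at least $h+2i$ on which $\|M_hw\|_2\le3hn^{-1/2}\|w\|_2$. The last $h$ rows of $M$ annihilate a subspace of this space of dimension at least $2i\ge i+1$. Hence $\s_{n-i}(M_m)\le\s_{n-i}(M)\le3hn^{-1/2}$.

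To prove (R3), let $\log^4n\le m\le n^{1/3}$. The bound on $\|M_m^+\|_{\HS}$ follows from \eqref{eq:neg-moment}. Let $x$ be the $j$th column of $M_m$ and let $N$ be the matrix of the other columns. The estimates above apply to $N$, with $(n-1,m-1)$ in place of $(n,m)$. So with very high probability $N$ has full row rank, $\|N^+\|=O(n^{1/2}/m)$, and $\|N^+\|_{\HS}^2=(1+O(m^{-1/2}\log n))n/m$. Since $x$ is independent of $N$, Theorem~\ref{thm:HW} shows that with very high probability
\[a:=x^T(NN^T)^{-1}x=\|N^+x\|_2^2=\big(1+O(m^{-1/2}\log n)\big)n/m.\]
Now $M_mM_m^T=NN^T+xx^T$. By the Sherman--Morrison formula,
\[P_{jj}=1-x^T(M_mM_m^T)^{-1}x=\frac1{1+a},\]
and the $j$th row of $M_m^+$ is $x^T(NN^T)^{-1}/(1+a)$. This row has norm at most $\|N^+\|a^{-1/2}=O(m^{-1/2})$. A union bound over $j$ completes the proof.
\end{proof}

\section{Approximate kernel vectors are unstructured}\label{app:unstructured}

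A unit vector in $\R^n$ is \emph{$(\delta,\delta')$-compressible} if it lies within distance $\delta'$ of a vector with at most $\delta n$ non-zero coordinates, and \emph{incompressible} otherwise. Given $\gamma_0,\mu\in(0,1)$, its \emph{least common denominator} is
\[\LCD(x)=\inf\big\{\theta>0:\dist(\theta x,\Z^n)<\min\{\gamma_0\theta,\mu n^{1/2}\}\big\}.\]
The following is due to Rudelson and Vershynin. It combines Lemmas 2.6, 3.6 and 4.8 of \cite{RV09}, in the numbering of the arXiv version, with a union bound over the $O(n)$ dyadic ranges of the least common denominator.

\begin{theorem}\label{thm:levels}
There are $\delta,\delta',\gamma_0,\mu,c\in(0,1)$, depending only on $\|\xi\|_{\psi_2}$, such that for $1\le m\le n^{1/3}$ the following holds with probability at least $1-e^{-cn}$. Every compressible unit vector $x$ has $\|M_mx\|_2\ge cn^{1/2}$, and every incompressible unit vector $x$ with $\LCD(x)\le e^{cn/m}$ has $\|M_mx\|_2\ge cn/\LCD(x)$.
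\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:unstructured}]
Assume that the conclusion of Theorem~\ref{thm:levels} holds and that $M_m$ has full row rank. By Theorem~\ref{thm:RV}, the latter fails with probability at most $e^{-cn}$.

Let $\xi'$ be an independent copy of $\xi$. By the Paley--Zygmund inequality and the subgaussian tail bound, there is a constant $K$ such that the event $\{|\xi|,|\xi'|\le K,\ |\xi-\xi'|\ge1\}$ has probability at least $1/K$. Let $\zeta\in[1/2\pi,K]$ have the law of $|\xi-\xi'|/2\pi$ conditioned on this event. For $|s|\le1$, the weight $e^{s(\xi+\xi')}/(\E e^{s\xi})^2$ is bounded below by a positive constant on this event. Thus, for real $t$,
\[1-\frac{|\E e^{(s+it)\xi}|^2}{(\E e^{s\xi})^2}=\E\Big[\frac{e^{s(\xi+\xi')}}{(\E e^{s\xi})^2}\big(1-\cos t(\xi-\xi')\big)\Big]\ge c'\,\E\dist(t\zeta,\Z)^2.\]
The left hand side of \eqref{eq:unstructured} is therefore at most $\exp\big(-\frac{c'}2\E\sum_{j\notin J}\dist(\zeta y_j,\Z)^2\big)$.

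Fix a value of $\zeta$ and a non-zero $y$ satisfying \eqref{eq:admissible}. Put $w=\zeta y$ and $\theta=\|w\|_2$. It suffices to show that
\begin{equation}\label{eq:lattice}
\sum_{j\notin J}\dist(w_j,\Z)^2\ge c''\min\{\theta^2,n\},
\end{equation}
with $c''>0$ independent of $c_0$. If $c_0$ is small enough, then \eqref{eq:admissible} gives $\theta\le e^{cn/m}$ and $\|M_mw\|_2<cn^{1/2}\min\{\theta,n^{1/2}\}$. By Theorem~\ref{thm:levels}, $w/\theta$ is incompressible and $\LCD(w/\theta)>\theta$.

If $\theta^2\le\delta n/8$, then at most $\delta n/2$ coordinates of $w$ exceed $1/2$ in absolute value. Delete these and the coordinates in $J$, which makes at most $\delta n$ coordinates in all. By incompressibility the remaining vector has norm at least $\delta'\theta$, and each of its coordinates satisfies $\dist(w_j,\Z)=|w_j|$. This proves \eqref{eq:lattice} in this case.

If $\theta^2>\delta n/8$, then $\dist(w,\Z^n)^2\ge\min\{\gamma_0^2\delta/8,\mu^2\}n$, by the definition of the least common denominator. The coordinates in $J$ contribute at most $c_0n/4$ to this, so \eqref{eq:lattice} holds once $c_0$ is small enough.
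\end{proof}

\end{document}
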